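# The faces of a consistent dimer model are vanishing cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Δ be any convex lattice polygon containing the origin in its interior. We prove that the faces of every consistent dimer model with polygon Δ, ordered by an internal perfect matching, form a distinguished basis of vanishing cycles of every generic Laurent polynomial with Newton polygon Δ. This confirms a prediction of Feng, He, Kennaway and Vafa. It also proves Conjecture 1.1 of Ueda and Yamazaki, which identifies the directed Fukaya category of the polynomial with the A∞-category of the dimer model.

## 1. Introduction

Fix a convex lattice polygon Δ with the origin in its interior, and put d = 2 Area(Δ). A Laurent polynomial W with Newton polygon Δ is *nondegenerate* if its truncation to each side of Δ has only simple roots. It then has d critical points, counted with multiplicity (Kouchnirenko). We call W *generic* if moreover these are Morse, with distinct nonzero critical values.

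A *dimer model* is a bipartite graph G on the torus T whose faces are discs. Consistency is meant in the sense of [IU1, Definition 3.5]. Across each edge draw an arrow with the white node on its left. (These arrows are opposite to those of [UY].) A perfect matching D is *internal* if the faces can be numbered f₁, f₂, … so that D consists exactly of the descending arrows. We call such a numbering *compatible*. The *characteristic polygon* of (G,D) is the convex hull of the height changes of perfect matchings relative to D. Every Δ occurs in this way [Gu, IU2].

Thicken G to an oriented surface Σ_G, using the cyclic order from T at white nodes and the opposite order at black nodes. Each face f gives a closed curve C_f ⊂ Σ_G, and these curves cross once on each edge of G. Feng, He, Kennaway and Vafa [FHKV] predicted that Σ_G is the mirror curve W⁻¹(0) and that the C_f are its vanishing cycles.

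**Theorem A.** *Let G be any consistent dimer model and D any internal perfect matching with characteristic polygon Δ. Let f₁,…,f_d be a compatible numbering, and let W be any generic Laurent polynomial with Newton polygon Δ. There is an orientation-preserving diffeomorphism ψ from the interior of Σ_G to W⁻¹(0) such that:*

1. *(ψC_{f₁},…,ψC_{f_d}) is, up to isotopy, a distinguished basis of vanishing cycles of W;*
2. *the map Arg∘ψ: G → T is homotopic to the inclusion.*

The pair (G,D) defines a directed A∞-category 𝒜^→ [FU1], [UY, §2]. Its objects are the faces. Each edge gives a morphism from the earlier to the later adjacent face, of degree 2 if the edge is in D and of degree 1 otherwise. Each node gives one operation, whose output is the D-edge at that node and whose inputs are the other edges. The sign is + at white nodes and − at black nodes.

**Theorem B.** *For the basis in Theorem A, the directed Fukaya category 𝔉uk W is quasi-equivalent to 𝒜^→. In particular, Conjecture 1.1 of [UY] holds for every Δ.*

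The conjecture asks only for one triple (W,G,D) for each polygon. Theorem B covers all of them.

### Previous results

The conjecture was known for the polygons of toric del Pezzo surfaces and their linear images [UY] (see also [UY2]), and for triangles [FU2]. Those proofs use explicit coamoebas. Forsgård [Fo] related coamoebas to dimers for circuits, and showed that the relation requires a maximality condition on the coamoeba which can fail.

For general (G,D), Futaki and Ueda [FU1] built an *abstract* Lefschetz fibration by declaring the C_f to be its vanishing cycles. Theorem A shows that its fibre and vanishing cycles are those of the Laurent polynomial. Abstract fibrations mirror to log Calabi–Yau surfaces and orbifolds are constructed in [HK, Si], and [Si] compares them with Laurent polynomials in one family of examples. Derived mirror symmetry for toric stacks is known by microlocal methods [Ku, GPS], but this does not identify a distinguished basis of vanishing cycles.

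### Consequences and scope

By Theorem A(2), the identification lifts to all covers of the torus. Hence the equivariant conclusions of [UY, Theorems 1.2 and 1.3] hold for every Δ, by the argument of [UY, §7]. Seidel's suspension theorem [Se2], applied as in [FU1, §4], now realizes the 3-Calabi–Yau A∞-category of G by Lagrangian spheres in the Hori–Vafa threefold uv + W = 0.

Conjecture 6.3 of [UY] additionally asks that Arg be *injective* on the embedded graph. We prove only the homotopy statement A(2), and make no claim about injectivity.

### Method

We put the vanishing cycles and the faces on one explicit surface F. We then show that both collections obey the same recursion, up to Hurwitz moves, when a vertex is added to Δ.

Surfaces like F appear in [LP]. The principle that a toric blow-up is mirror to adding vanishing cycles appears in [Ke, HK, Si]. Cutting a polygon by deleting dimer edges is used in [Gu]. The relation between square moves and Dehn twists is familiar from [STWZ].

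## 2. A model for the fibre

Let v_i, i ∈ ℤ/n, be the vertices of Δ in counterclockwise order. Let M be the dual lattice, with the dual orientation, and let T = M_ℝ/M. Embed M in ℤⁿ by m ↦ (⟨m,v_i⟩). Write **1** = (1,…,1), write **1**_I for the indicator vector of a set I, and put **i** = √−1.

### 2.1 Hurwitz moves

Curves are taken up to isotopy, and τ_a is the right-handed Dehn twist about a. Hurwitz equivalence of tuples of curves is generated by

(a,b) ∼ (τ_a b, a) ∼ (b, τ_b⁻¹a).

It preserves the product Π = τ_{V₁}⋯τ_{V_d}. We use the following standard facts:

(2.1) (V₁,…,V_d) ∼ (ΠV_d, V₁,…,V_{d−1}).

(2.2) (V₁,…,V_d) ∼ (V_d^∨,…,V₁^∨), where V_j^∨ = τ_{V₁}⋯τ_{V_{j−1}}V_j.

(2.3) τ_aτ_b a = b if a and b cross exactly once.

Vanishing paths are listed clockwise at the base point, as in [Se1, §16]. For a base point t ≫ 0, the distinguished bases of a generic W form one Hurwitz class. Its product is the counterclockwise monodromy at infinity.

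We also allow Morse polynomials with repeated critical values. One path may then carry several disjoint cycles, and the class is that of a small generic perturbation. The class is preserved by parallel transport through nondegenerate polynomials. Indeed, the compactified fibres stay transverse to the toric boundary, and the non-generic polynomials form a proper algebraic subset.

Suppose some critical values lie on a circle about 0, at arguments −2πϑ with 0 ≤ ϑ < 1. Their *radial paths* start at t ≫ 0, turn clockwise through 2πϑ, and then go radially inward. The distinguished order of these paths is that of decreasing ϑ.

### 2.2 The surface F

For i ∈ ℤ/n and k ∈ ℤ, take a strip S_i(k) = [0,1]×ℝ with its standard orientation. For all k and l, attach a thin band B_i(k,l), compatibly with orientations. It runs from height l on the right edge of S_i(k) to height −k on the left edge of S_{i+1}(l). Call the resulting surface F̃.

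A vector x ∈ ℤⁿ acts on F̃. It maps S_i(k) to S_i(k+x_i) by

(s,y) ↦ (s, y − (1−s)x_{i−1} + s x_{i+1}),

and maps B_i(k,l) to B_i(k+x_i, l+x_{i+1}).

The subgroup M acts freely, because v_{i−1} and v_{i+1} lie on opposite sides of ℝv_i. The quotient F = F̃/M is a compact oriented surface with

χ(F) = −Σ det(v_i,v_{i+1}) = −d.

Let h be the action of **1** on F. Let γ_x be the closed curve passing once through each S_i(x_i) and each B_i(x_i,x_{i+1}).

Collapsing strips to vertices and bands to edges gives a graph K. The map F̃ → K is equivariant and is a homotopy equivalence. Therefore equivariant homotopies between maps from a free M-complex to F̃ can be checked in K.

For p ∈ ℤ, let Q_i(p) be the union of all strips of types i and i+1 and the bands B_i(k,l) with k−l ∈ {p,p+1}. It is contractible. It contains one whole boundary line of F̃, which in the boundary orientation passes the bands (k,l), (k+1,l), (k+1,l+1), …. This indexes the boundary lines by the pairs (i,p). The corresponding boundary circle of F has class in M equal to the primitive outward normal of the side [v_i,v_{i+1}].

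### 2.3 The standard marking

For β ∈ ℂⁿ put

W_β = Σ Z_i, Z_i = exp ℓ_i, ℓ_i = ⟨u,v_i⟩ + β_i, u ∈ M_ℂ.

This is a nondegenerate Laurent polynomial on M_ℂ/2π**i**M. It is Morse for general β, by Sard's theorem.

Fix a small η > 0, a number t with |t| ≫ 0, and a value of log t. Define the convex *neck regions*

N_i(k) = {u : |ℓ_i − log t − 2π**i**k| < η, and |Z_j| < η|t| for j ≠ i}.

Join N_i(k) to N_{i+1}(l) by the *standard segment*

(2.4) ℓ_i = log t + 2π**i**k + log ξ, ℓ_{i+1} = log t + 2π**i**l + log(1−ξ),

where η/4 ≤ ξ ≤ 1−η/4. By convexity of Δ, all other terms are o(|t|) along it.

Map F̃ equivariantly to M_ℂ by sending strips into neck regions and bands onto standard segments. On the image, all terms are O(|t|), the ratio W_β/t is close to 1, and |dW_β/t| is bounded below. The Newton flow pushes any map with these three properties into the fibre, continuously in parameters. We make such corrections without further comment.

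For |t| ≫ 0, W_β − t is a Viro polynomial for the triangulation of Δ by the triangles (0,v_i,v_{i+1}). By complex patchworking [Vi] (see also [Mi]), its zero set is obtained by gluing the curves Z_i + Z_{i+1} = t along the necks Z_i = t. In M_ℂ, each piece is the universal abelian cover of the pair of pants X + Y = 1. That pair of pants is a thickening of the real interval 0 < X < 1 together with circles around its two ends.

Hence our map is homotopic to a diffeomorphism int F → W_β⁻¹(t), which we call the *standard marking*. It preserves orientation, since near the right edge of S_i(k) the coordinates (s,y) increase with (Re ℓ_{i+1}, Im ℓ_{i+1}).

The marking is continuous in β and log t. Adding 2π**i** to log t or to some β_i only relabels the strips. We obtain the following.

**Lemma 2.1.** *Under the standard marking, the monodromy at infinity is h. The distinguished bases of the Morse polynomials W_β define a single Hurwitz class 𝓗_Δ on F. This class is ℤⁿ-invariant and has product h.* ∎

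## 3. Putting a dimer model on F

### 3.1 Labels and heights

Write e⁻ and e⁺ for the tail and head of the arrow across an edge e. A perfect matching is internal exactly when the remaining arrows contain no directed cycle [FU1, Lemma 3.1]. Let G̃ be the lift of G to M_ℝ.

A *Δ-dimer* is a dimer model G with an internal perfect matching D and two further pieces of data. Each edge has a label I(e), a nonempty proper cyclic interval in ℤ/n. Each face f of G̃ has a height H(f) ∈ ℤⁿ. We require:

- **(L1)** At each node the labels partition ℤ/n and occur in counterclockwise order.
- **(L2)** H(e⁺) − H(e⁻) = **1**_{I(e)} − [e∈D]·**1**.
- **(L3)** H(f+m) = H(f) + m for m ∈ M.

Here [e∈D] is 1 if e ∈ D and 0 otherwise. Each D_i = {e : i ∈ I(e)} is a perfect matching, and H_i is its height function relative to D.

We use the following known facts. A dimer model is consistent if and only if it is *properly ordered* [IU1, §4]. This means that its zigzag paths have nonzero classes and no self-intersections, that those of equal class are disjoint, and that their cyclic order at each node is the cyclic order of their classes. A properly ordered model has 2 Area(Δ) faces [Gu, Theorem 3.1]. The corner matchings containing a given edge form the interval cut out by its two zigzag directions [Gu, Lemma 3.2 and Proposition 3.6].

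Consequently every pair (G,D) in Theorem A is a Δ-dimer, with the D_i its corner matchings. Conditions (L2) and (L3) fix our sign convention for height changes; the other convention differs by −1 on T.

Conversely, every Δ-dimer is consistent.

**Lemma 3.1.** *In a Δ-dimer, the zigzag paths are the components of the symmetric differences D_i △ D_{i+1}. Orient such a component z so that its D_i-edges run from black to white. Its class m_z is then the primitive outward normal of [v_i,v_{i+1}]. If z has 2p edges, of which q lie in D, then p−q is the lattice distance ρ_i from 0 to that side. The model is consistent and has d faces.*

*Proof.* The first assertion follows from (L1). We say that z has *type i*. The arrows across z form a closed directed path homologous to z, so (L2) and (L3) give

⟨m_z,v_i⟩ = ⟨m_z,v_{i+1}⟩ = p − q ≥ 0.

Suppose p = q. Then every node of z is matched along z. Some node of z has valence at least 3. At every node of that colour on z, replace the two arrows across z by the rest of the cycle around the node. This gives a nonempty closed directed path avoiding D, a contradiction.

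So p > q. Since z is embedded, m_z is primitive. Now (L1) says that G is properly ordered. ∎

Contracting a 2-valent node gives a Δ-dimer with the same faces, heights and numbering.

A face f is a *source* if all its incoming arrows lie in D. *Flipping* f replaces D by D △ ∂f and adds **1** to H on all lifts of f. Flipping f₁ gives a Δ-dimer with numbering f₂,…,f_d,f₁.

**Lemma 3.2.** *Any two choices (D,H) and (D°,H°) on the same labelled graph are related by flips and by adding a constant to H.*

*Proof.* After adding a constant, H° = H + a·**1** for a periodic integer function a ≥ 0. By (L2),

[e∈D°] = [e∈D] + a(e⁻) − a(e⁺).

So every arrow entering the set where a is maximal lies in D. That set therefore contains a source. If a ≠ 0, flip this source and induct on Σa. ∎

We also use the following *rounding* construction. Choose r_i ≥ 0 with Σr_i = 1 and Σr_iv_i = 0, and put r(x) = Σr_ix_i. Replace H(f) by H(f) − ⌊r(H(f))⌋**1**, so that 0 ≤ r(H) < 1. Then (L2) holds with

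(3.1) D = {e : r(H(e⁻)) + r(**1**_{I(e)}) ≥ 1}.

Summing (L2) around a node shows that this D is a perfect matching. It is internal if all r_i are positive.

### 3.2 The map κ

For x ∈ ℤⁿ and a proper interval I, let U(x,I) ⊂ F̃ be the union of the strips S_i(x_i), i ∈ I, and the bands between consecutive ones. This set is contractible.

For a node ν of G̃, let e_ν be its D-edge. Put

x(ν) = H(e_ν⁺), I_ν = (ℤ/n) ∖ I(e_ν), U_ν = U(x(ν), I_ν).

For an edge e put U_e = U(H(e⁻), I(e)) if e ∉ D, and U_e = U_ν if e = e_ν.

Going around ν from the face e_ν⁺, each coordinate H_i with i ∈ I_ν first changes at the edge whose label contains i. Hence U_e ⊂ U_ν whenever ν is an end of e.

There is therefore an equivariant map G̃ → F̃ sending the midpoint of each e into U_e and the half-edges at each ν into U_ν. It is unique up to equivariant homotopy. It defines a homotopy class

κ: Σ_G ≃ G → F.

**Proposition 3.3.** *The map κ is homotopic to an orientation-preserving diffeomorphism.*

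*Proof.* The oriented boundary circles of Σ_G are the zigzag paths, oriented as in Lemma 3.1. The lifted zigzags of type i are the level lines of H_i − H_{i+1}. They are parallel and equally oriented. So for each p exactly one of them, z, separates the values p and p+1.

We can choose κ to send the edge midpoints of z into strips of types i and i+1. At a node matched along z, both midpoints go to the same strip. At any other node ν they are joined through the band B_i(x_i(ν), x_{i+1}(ν)), which lies in Q_i(p). Thus z maps into the contractible set Q_i(p).

By Lemma 3.1, z has the same oriented period as the boundary line in Q_i(p). So after a homotopy, κ restricts to an orientation-preserving homeomorphism of boundaries.

It follows that κ has degree one and is surjective on π₁. Both surfaces have Euler characteristic −d, so their fundamental groups are free of the same rank. Hence κ is an isomorphism on π₁. The Dehn–Nielsen–Baer theorem for surfaces with boundary finishes the proof. ∎

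**Proposition 3.4.** *Let f be a source, and let κ^f be the map obtained after flipping f. Then κ(C_f) = γ_{H(f)} and κ^f ≃ κ∘τ_{C_f}.*

*Proof.* The faces around a node are distinct, since they increase in the numbering. So ∂f is an embedded cycle. Call the other edges at its nodes *legs*.

Fix a lift of f. For each node ν on it, U_ν collapses into the circle γ_{H(f)} ⊂ K, both before and after the flip. The sets U_e for legs are unchanged, as are the sets U_ν at nodes lying on no lift of f. So we need only compare two maps to this circle, relative to the midpoints of the legs. Identify the circle with ℝ/nℤ.

List the edges of f counterclockwise as e₀,…,e_{2p−1}, with the even ones outgoing. The node between e_{2j} and e_{2j+1} is white. By (L1), the labels lift to adjacent intervals J₀ > J₁ > J₂ > ⋯ of integers. Continuous lifts of the two maps to ℝ are given as follows.

- Before the flip, lift I_ν at both ends of e_{2j+1} to the gap between J_{2j+1} + jn and J_{2j+1} + (j+1)n.
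- After the flip, lift I_ν at both ends of e_{2j} to the gap between J_{2j} + jn and J_{2j} + (j+1)n.

In both cases ∂f has degree

w(f) = p − (1/n) Σ_{e∈∂f} |I(e)|.

This formula defines an integer for every face. It is positive, because two consecutive labels have total size at most n, with equality only at a 2-valent node. The sum of w over all faces is #edges − #nodes = #faces. Hence

(3.2) w(f) = 1 for every face f.

This proves the first assertion.

The two lifts agree on the legs at white nodes. On the legs at black nodes, the second exceeds the first by n. So the flip inserts one counterclockwise copy of ∂f into each path from a white leg to a black leg. In Σ_G the white legs lie to the right of ∂f and the black legs to the left. This insertion is therefore the right-handed twist. ∎

Define

Γ = (γ_{H(f_d)}, …, γ_{H(f₁)}).

Flip f₁,…,f_d in turn. This adds **1** to H and so replaces κ by hκ. Proposition 3.4 and (2.2) give

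(3.3) (κC_{f₁},…,κC_{f_d}) ∼ Γ, and Γ has product h.

Call G *good* if Γ ∈ 𝓗_Δ. This does not depend on the compatible numbering, since two such numberings differ by exchanges of consecutive faces with disjoint curves C_f. A flip changes Γ by the move (2.1). So by Lemmas 2.1 and 3.2, goodness does not depend on (D,H) either. It is also unchanged by contracting 2-valent nodes.

## 4. Adding a vertex

In §§4–6, a, b, c are consecutive indices. We let Δ′ be the convex hull of the vertices other than v_b, and assume that 0 lies in its interior. Primes denote objects attached to Δ′. Write

v_b = λv_a + μv_c, with λ, μ > 0 and σ := λ+μ > 1.

The lattice M acts on triples (k,j,l) ∈ ℤ³ through the coordinates a, b, c. It preserves

δ(k,j,l) = λk + μl − j.

Order ℤ³ by declaring the steps (1,0,0), (0,0,1), (0,−1,0) and **1** = (1,1,1) to be increasing. Each step strictly increases δ, so distinct points of an M-orbit are incomparable.

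By an *upper set* we mean an upward closed set of the form O = {j ≤ J(k,l)}, where J: ℤ² → ℤ. Upward closure says that

(4.1) J is nondecreasing in each variable, and J(k+1,l+1) ≥ J(k,l) + 1.

For any M-equivariant J, the function J − λk − μl is periodic. Summing over ℤ²/M gives

(4.2) Σ (J(k,l) − J(k−1,l−1) − 1) = (σ−1) det(v_a,v_c) = d − d′.

So if O is an invariant upper set, then O ∖ (O+**1**) consists of q := d−d′ orbits.

For x = (k,j,l), draw a *strand* s_x from the right edge of S_a(k) to the left edge of S_c(l). It runs through B_a(k,j), straight across S_b(j), and through B_b(j,l). In the first band, strands with larger l run higher. In the second, strands with smaller k run higher. Make these choices M-equivariantly. Then:

- two strands meet exactly when j = j′ and (k−k′)(l−l′) > 0;
- the feet on S_a(k) are ordered upward lexicographically by (j,l);
- the feet on S_c(l) are ordered downward lexicographically by (j,k).

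By (4.1), the *top strands* s_{(k,J(k,l),l)} of an upper set are disjoint, and their feet occur in the order prescribed for the bands of F̃′. For invariant O, thickening them gives an orientation-preserving embedding

ι_O: F′ → F.

On graphs, it replaces the edge from S_a(k) to S_c(l) by the path through S_b(J(k,l)), and fixes everything else.

Put x↓ = (k,j−1,l). Let E_x be the closed curve formed by s_x, s_{x↓} and two vertical segments joining their feet. Note that hE_x = E_{x+**1**}.

**Lemma 4.1.**

1. *If x and y are distinct minimal elements of an upper set, then E_x and E_y are disjoint. In particular, E_x projects to a simple closed curve in F.*
2. *If O is invariant and x is minimal in O, then ι_{O∖Mx} ≃ τ_{E_x}ι_O.*

*Proof.* If x is minimal in O, then O∖{x} is also an upper set. Its top strands are those of O, with s_x replaced by s_{x↓}. So every other top strand misses both of these, and has no foot between their feet. Apply this to O and to O∖{y}, and then exchange the roles of x and y. This proves disjointness. All points of Mx are minimal in {δ ≥ δ(x)}, which gives the rest of (1).

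For (2), the spine of ι_O(F̃′) meets E_x only along s_x. After a small push they cross once, at the end in S_a(k). There the spine heads right, and a right turn leads down to s_{x↓}. So the twist replaces s_x by s_{x↓}. ∎

Let O be invariant. List the orbits in O ∖ (O+**1**) as Mx₁,…,Mx_q, so that each is minimal once the preceding ones are removed. For **V**′ ∈ 𝓗_{Δ′} put

St(O) = (E_{x_q}, …, E_{x₁}, ι_O**V**′).

**Lemma 4.2.** *The Hurwitz class of St(O) depends only on O. If St(O₁) and St(O₂) both have product h, they are Hurwitz equivalent.*

*Proof.* Two listings differ by exchanges of simultaneously minimal orbits. The corresponding curves are disjoint by Lemma 4.1(1). Hurwitz moves on **V**′ are carried to Hurwitz moves by ι_O. This proves the first assertion.

Suppose the product is h, and let x be any minimal element of O. We may take x₁ = x. Lemma 4.1(2) and (2.1) give

St(O) ∼ (E_{x_q},…,E_{x₂}, ι_{O∖Mx}**V**′, E_x) ∼ (E_{x+**1**}, E_{x_q},…,E_{x₂}, ι_{O∖Mx}**V**′).

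The last tuple is St(O∖Mx). Both O₁ and O₂ reduce to O₁∩O₂ by removing finitely many minimal orbits. ∎

## 5. The recursion for Laurent polynomials

**Proposition 5.1.** *There is an invariant upper set O with St(O) ∈ 𝓗_Δ.*

*Proof.* Take a Morse polynomial W′ = Σ_{i≠b} Z_i. After translating u, assume β_a = β_c = 0. Choose α ∈ ℝ so that δ+α has no zero on ℤ³. For small ε > 0 put

W = W′ + Z_b, β_b = log ε + 2π**i**(α − ½), O = {δ+α > 0}.

We compute with the trinomial P = Z_a + Z_b + Z_c and then control the other terms.

**Step 1: a one-variable equation.** Let w = (1−y)y^{−σ}. Its only critical point is y₀ = σ/(σ−1), with a negative value −w₀.

For each φ ∈ [−π,π] we define a bounded arc in the y-plane from 1 to 0, on which arg w = φ.

- For φ = 0, take the interval [0,1].
- For 0 < φ ≤ π, let y be the apex of the triangle below the base [0,1] with angle ϑ at 0 and angle φ−σϑ at 1. Here 0 < ϑ < φ/σ. For φ = π this arc starts at y₀, and we precede it by [1,y₀].
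- For φ < 0, take the complex conjugate arc.

On each arc |w| increases from 0 to ∞, so y is a continuous function of |w|. We take log(1−y) to be its branch on the closed half-plane containing the arc. Then log w + σ log y = log(1−y).

**Step 2: explicit paths.** Write Im log t = 2πθ. For x = (k,j,l) put

φ = 2π(δ(x) + α − ½ + (σ−1)θ).

Suppose |φ| ≤ π. For 0 < ξ < 1, let y be the point of the arc in Step 1 with

|w| = ε|t|^{σ−1} ξ^λ (1−ξ)^μ.

Define a path ω_x(ξ) in M_ℂ by

ℓ_a = log t + 2π**i**k + log(ξy), ℓ_c = log t + 2π**i**l + log((1−ξ)y).

Substitution in ℓ_b = β_b + λℓ_a + μℓ_c gives

ℓ_b = log t + 2π**i**j + log(1−y).

So P = t on ω_x. Cut the path off near ξ = 1 where (1−ξ) + |w| = η/4, and near ξ = 0 where ξ + |w| = η/4. These endpoints vary continuously with t.

**Step 3: the other terms are negligible.** Assume ε ≤ 1 and |t| ≥ 1. On the retained path, Z_a, Z_b and Z_c are O(|t|). Also |Z_b|/ε ≥ const·|t|. This is clear where |w| ≥ η/8. Elsewhere y is near 1 and both ξ and 1−ξ are at least η/8, so it follows from |Z_b|/ε = |Z_a|^λ|Z_c|^μ.

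For large |t|, the point Re u/log|t| therefore lies within O(1/log|t|) of the triangle

{⟨·,v_a⟩ ≤ 1, ⟨·,v_c⟩ ≤ 1, ⟨·,v_b⟩ ≥ 1}.

The vertices of this triangle are the linear functions equal to 1 on the side [v_a,v_c] of Δ′ and on the sides [v_a,v_b] and [v_b,v_c] of Δ. Each of them is less than 1 at every v_i with i ∉ {a,b,c}. Hence (W−P)/t and its derivatives tend to 0 near our paths as |t| → ∞, uniformly in ε. In particular, ω_x runs from N_a(k) to N_c(l).

In the coordinates (ℓ_a,ℓ_c), we have dP = (Z_a+λZ_b, Z_c+μZ_b). On {P = t}, the quantity dP/t can therefore be small only near points where

(5.1) (Z_a,Z_b,Z_c) = t(λ,−1,μ)/(σ−1).

These are the critical points of P. They are Morse, since the Hessian determinant is λμ(1−σ)Z_b². Outside fixed neighbourhoods of them, our paths can be pushed into W⁻¹(t), uniformly as in §2.3.

**Step 4: for fixed ε and |t| → ∞, the path ω_x represents s_x.** Where ξ is near 1 and |w| is bounded, Z_c/t → 0 and (Z_a,Z_b)/t is close to (y,1−y). Deforming φ to 0 turns this portion into the standard segment of B_a(k,j), with ends remaining in the neck regions. Where |w| is large, y is near 0, and the path lies in N_b(j). The portion with ξ near 0 similarly gives B_b(j,l).

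**Step 5: the new vanishing cycles.** Taking logarithms in (5.1) shows that the critical points of P in M_ℂ are indexed by x ∈ O ∖ (O+**1**). Their critical values have a common modulus R = const·ε^{−1/(σ−1)}, and arguments 2πθ_x, where

θ_x = −(δ(x)+α)/(σ−1) ∈ (−1,0).

On the ray θ = θ_x, the path ω_x has φ = −π and the path ω_{x↓} has φ = π. They coincide where |w| ≤ w₀. For |t| > R, their portions with |w| ≥ w₀ form an embedded circle. It shrinks to the critical point as |t| decreases to R.

Since R → ∞ as ε → 0, Step 3 shows that the Morse point and this family of circles persist for W. By Step 4, the circle becomes E_x for |t| ≫ R. It is essential, since E_x is a 4-cycle in K. An essential embedded circle in the local annulus of a Morse point is the vanishing cycle. Thus E_x is the vanishing cycle of the radial path.

**Step 6: the old vanishing cycles.** Fix t₀ large, and then take ε small. The d′ critical points of W′ persist for W, together with their thimbles over a distinguished system based at t₀.

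For real t ≥ t₀ we have θ = 0, and |φ| < π holds exactly when x is the top of its column in O. Map F̃′ to the fibre of W over t as follows. Send strips to neck regions. Send the bands of the side [v_a,v_c] to the paths ω_x. Send all other bands to their standard segments; Z_b/t is small there, because the other sides of Δ′ are sides of Δ.

The positive real axis contains no critical value of P, so Step 3 makes this a continuous family for all t ≥ t₀. At t₀ we have w ≈ 0, and the map is a small perturbation of the standard marking of W′. For t ≫ R it is ι_O, by Step 4. Extending the old vanishing paths along the real axis therefore gives the cycles ι_O**V**′.

We have found q + d′ = d critical points, which is all of them. The radial paths come first in the distinguished order, by decreasing δ, followed by the old paths. The resulting basis is St(O). ∎

## 6. The recursion for dimer models

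We first record a property of any Δ-dimer.

**Lemma 6.1.** *For each i and k, the edges of G̃ separating the values k and k+1 of H_i form a single line L_i(k). The intersection L_i(k) ∩ L_{i+1}(l) is nonempty and connected.*

*Proof.* The level curves of H_i are the lifts of the disjoint embedded cycles forming D_i △ D. A node ν lies on one of them exactly when i ∈ I_ν, and the level is then x_i(ν). So κ can be chosen to map a curve of level k into S_i(k).

Since κ is injective on π₁, no level curve is closed. Each is therefore periodic under a generator m of M ∩ v_i^⊥. Two curves of the same level would give distinct embedded cycles in the graph G̃/ℤm, both mapping with degree ±1 to the annulus S_i(k)/ℤm. By Proposition 3.3 they would be freely homotopic up to orientation, which is impossible in a graph.

The lines L_i(k) and L_{i+1}(l) have different slopes, so they meet. Take two common nodes and join them by a segment of each line. The resulting loop maps, up to homotopy, into the contractible set S_i(k) ∪ B_i(k,l) ∪ S_{i+1}(l). So the two segments are homotopic reduced paths in a graph, and they coincide. ∎

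**Proposition 6.2.** *If all Δ′-dimers are good, then all Δ-dimers are good.*

*Proof.* Let G be a Δ-dimer. We may assume it has no 2-valent nodes.

**Step 1: deleting edges.** Call an edge *short* if its label is {b}. No label is the complement of {b}, since there are no 2-valent nodes.

Apply rounding (3.1) with r_b = 0 and all other r_i > 0. This is possible because 0 is interior to Δ′. Then no short edge lies in D. The function r(H) is constant across short edges, strictly increases along all other arrows outside D, and strictly decreases along arrows in D.

The short arrows form a forest. Indeed, along an unoriented simple cycle of short arrows, all H_i with i ≠ b are constant. By (L3) the cycle is null-homologous, so it bounds a disc containing a node. That node has at least three corners, so it lies on a zigzag whose type is neither a nor b. This zigzag has no short edge and cannot leave the disc, contradicting Lemma 3.1.

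It follows that D is internal. It also follows that deleting the short edges and omitting the index b gives a Δ′-dimer G′. Each face of G′ is a tree of faces of G, which we call a *block*.

Number the blocks g₁,…,g_{d′} by nondecreasing r(H). Number the faces of G compatibly, block by block. Flipping all faces of the first block has the same effect on G′ as flipping g₁. Afterwards, D again contains no short edge.

Let κ_p and κ′_p be the maps obtained after flipping the first p blocks. The inclusion Σ_{G′} ⊂ Σ_G gives embeddings

ι_p = κ_p ∘ (κ′_p)⁻¹: F′ → F, 0 ≤ p ≤ d′.

**Step 2: each ι_p is given by a monotone function J_p.** Fix p. The lines L_a(k) and L_c(l) are the same in G and G′. By Lemma 6.1 for G′, they meet in a connected set.

At a node ν of this set, a and c lie in I_ν. Since e_ν is not short, a, b, c occur consecutively in I_ν. Any label inside I_ν that contains a and c therefore contains b. So the whole intersection lies on a single line L_b(j). Define J_p(k,l) = j.

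The line L_a(k) meets each of the disjoint ordered lines L_b(j) in a connected set, so it meets them in order. The same holds for the lines L_c(l). The two orders agree, because v_b and v_c lie on the same side of ℝv_a. Hence J_p is nondecreasing in l. By symmetry it is nondecreasing in k.

The graph map K′ → K defined by J_p sends U′_ν into U_ν at every node. By the uniqueness in the definition of κ, it represents ι_p.

**Step 3: the effect of one block.** Suppose g_p consists of N_p+1 faces, and choose a lift of it. On these faces H_a = k and H_c = l are constant. The values of H_b fill an interval [j₀,j₁] with j₁−j₀ ≤ N_p.

Flipping the block does not affect nodes away from its lifts. Consider a node ν on the chosen lift with a,c ∈ I_ν. Before the flip, e_ν enters the block; after the flip, it leaves the block. In both cases (L2) gives

x_a(ν) = k, x_c(ν) = l, j₀ ≤ x_b(ν) ≤ j₁.

Such nodes exist both before and after the flip, by Proposition 3.4 for G′.

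So J_p and J_{p−1} agree outside the orbit of (k,l), and both take values in [j₀,j₁] at (k,l). The decrease J_{p−1}(k,l) − J_p(k,l) is therefore at most N_p.

On the other hand, J_{d′}(k,l) = J₀(k−1,l−1) + 1 for all k and l. By (4.2), the total decrease is d − d′ = ΣN_p. So equality holds at every step:

J_{p−1}(k,l) = j₁, J_p(k,l) = j₀, j₁−j₀ = N_p.

In particular, the block is a chain u₀ → ⋯ → u_N, where N = N_p and H_b(u_s) = j₀+s.

The functions J_p decrease with p. Hence, at every point of ℤ²,

J_p(k,l) ≥ J_{d′}(k,l) ≥ J_p(k−1,l−1) + 1.

So J_p satisfies (4.1) and defines an invariant upper set O_p, with O_{d′} = O₀+**1**. The intermediate functions between J_{p−1} and J_p are convex combinations of these two, and so also satisfy (4.1). Thus O_p is obtained from O_{p−1} by removing the successively minimal orbits of y_N,…,y₁, where y_s = (k,j₀+s,l).

**Step 4: Hurwitz moves.** For this block write

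γ_s = γ_{H(u_s)}, E_s = E_{y_s}, c_s = κ_{p−1}(C_{u_s}).

By Lemma 4.1(2) and its proof, E_s crosses γ_s once and τ_{E_s}γ_s = γ_{s−1}. By (2.3), E_s = τ_{γ_s}γ_{s−1}.

Two faces of the block can share only short edges, since r(H) is constant on the block. So consecutive curves c_s cross once, and the other pairs are disjoint. Proposition 3.4 gives γ_s = τ_{c₀}⋯τ_{c_{s−1}}c_s. Therefore

E_s = τ_{c₀}⋯τ_{c_{s−2}}(τ_{c_{s−1}}τ_{c_s}c_{s−1}) = c_s for s ≥ 1.

By (2.2), the part of Γ belonging to this block satisfies

(γ_N,…,γ₀) ∼ (c₀,…,c_N) = (γ₀,E₁,…,E_N) ∼ (E₁,…,E_N,γ_N).

Moreover

γ_N = ι_{p−1}γ′_{H′(g_p)} and ι_p = τ_{E₁}⋯τ_{E_N}ι_{p−1}.

Make these moves in every block. Then move each curve ι_{p−1}γ′_{H′(g_p)} to the right past the E-curves of the earlier blocks. It becomes ι₀γ′_{H′(g_p)}. We obtain

Γ ∼ (E_{x_q},…,E_{x₁}, ι_{O₀}Γ′).

Since G′ is good, this tuple is St(O₀). Its product is h by (3.3). Lemma 4.2 and Proposition 5.1 now give Γ ∈ 𝓗_Δ. ∎

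## 7. Proof of Theorem A

It suffices to prove the following statement.

> **(★)** There is an orientation-preserving diffeomorphism Σ_G → F which lifts M-equivariantly and takes (C_{f₁},…,C_{f_d}) into 𝓗_Δ.

Indeed, apply the standard marking, deform W_β to W through nondegenerate polynomials, and move the base point to 0. This gives ψ and assertion (1). Parallel transport lifts to the covers. Any two equivariant maps G̃ → M_ℝ are homotopic by linear interpolation, which gives (2).

By (3.3), a good dimer satisfies (★).

### 7.1 Triangles

Let r_i be the barycentric coordinates of 0, and take β = 0. The critical point equations are Z_i = r_it. Their solutions in M_ℂ are indexed by the x ∈ ℤ³ with 0 ≤ r(x) < 1. These form d orbits under M.

The critical point indexed by x lies on the real plane Im ℓ_i = 2π(x_i − r(x)). On this plane W is exp(−2π**i**r(x)) times a positive, proper, strictly convex function. So the plane is the thimble over the outward ray, and its large level curves are γ_x. The radial paths therefore give the basis (γ_x), ordered by decreasing r(x).

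Now take a Δ-dimer without 2-valent nodes. All nodes are trivalent and all labels are singletons. Along a face the labels decrease cyclically, while the arrows alternate between incoming and outgoing. So each label occurs in both directions at every face.

The set of vectors H(f) + j**1**, j ∈ ℤ, is thus closed under adding and subtracting each unit vector. It is therefore ℤ³. After rounding, the heights are exactly the x with 0 ≤ r(x) < 1. Each orbit occurs once, since there are d faces. Numbering by r(H) makes Γ the basis above, so G is good.

### 7.2 Induction

By Proposition 6.2, all Δ-dimers are good whenever three vertices of Δ span a triangle with 0 in its interior. One adds the remaining vertices one at a time.

Suppose there is no such triangle. Then 0 lies on a diagonal of Δ. Take two vertices on opposite sides of this diagonal. If the segment between them missed 0, they and one end of the diagonal would span a triangle with 0 in its interior. So there is just one vertex on each side, and Δ is a quadrilateral whose diagonals meet at 0.

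### 7.3 The remaining quadrilaterals

**One good dimer.** Choose positive weights with

r₁+r₃ = r₂+r₄ = 1 and r₁v₁+r₃v₃ = r₂v₂+r₄v₄ = 0.

Put A(x) = r₁x₁+r₃x₃ and B(x) = r₂x₂+r₄x₄. Let

X = {x ∈ ℤ⁴ : 0 ≤ A(x) < 1, 0 ≤ B(x) < 1}.

Take W = P + εQ, where P = z^{v₁}+z^{v₃}, Q = z^{v₂}+z^{v₄}, and ε > 0 is small. Its critical points in M_ℂ are indexed by X. The critical values are

p₀ exp(−2π**i**A(x)) + εq₀ exp(−2π**i**B(x)),

with p₀, q₀ > 0. They lie on small circles whose centres lie on a large circle.

Fix x. Rotate the coefficients of P through the angle 2πA(x) and those of Q through 2πB(x). At the end of this deformation, the plane Im ℓ_i = 2πx_i is a thimble over a positive real ray, with vanishing cycle γ_x.

Undoing the rotation drags this ray to the following path. It follows the radial path to the small circle, turns clockwise around that circle through 2π(B(x)−A(x)), and goes inward. These paths form a distinguished system. So 𝓗_Δ contains the tuple (γ_x), x ∈ X/M, in decreasing lexicographic order of (A,B).

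Identify X with ℤ² by x ↦ (x₁−x₃, x₂−x₄). Neighbouring grid points differ by a unit vector of ℤ⁴. Direct each grid edge so that a coordinate x_i increases, and label it {i}. Thus east, north, west and south have labels 1, 2, 3, 4.

In each square add the diagonal arrow from the sink to the source, labelled by the two unused indices. The dual graph is a Δ-dimer, with D the set of diagonals and H(x) = x. The lexicographic order is compatible, so this dimer is good.

**All other dimers.** By [GK, Theorem 2.5], any two consistent (in their terminology, minimal) dimer models with the same polygon are related by square moves and by contracting or expanding 2-valent nodes. The latter operations preserve (★). So do flips, since

(C_{f₁},…,C_{f_d}) ∼ τ_{C_{f₁}}(C_{f₂},…,C_{f_d},C_{f₁}).

Consider a square move at a quadrilateral face f. It replaces ∂f by a smaller square with opposite colours, joined to the old nodes by four new edges. Call the result G°.

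After flips, we may assume f comes first. By (3.2) its four labels partition ℤ/n, so its nodes have valence at least 3. The arrows around these nodes show that both heads of outgoing arrows of f precede both tails of incoming arrows.

Move f to just after the later of the two heads. This numbering is compatible with the matching on G° that consists of D∖∂f and the four joining edges. Label each joining edge by the union of the two labels it replaces, and each new side by the label of the opposite old side. This makes G° a Δ-dimer with the same heights away from f.

Moving f in this way is realized by Hurwitz moves. They apply τ_{C_f} to the curves of the heads and fix the others. It remains to identify the resulting curves with the faces of G°.

The two surfaces agree outside an annulus around C_f. Measure displacement in this annulus in counterclockwise turns, along paths from an old white node to an old black node. In Σ_G, the arcs of the tail curves have displacement +¼, and those of the head curves have displacement −¼.

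In Σ_{G°} the two sides of the annulus are exchanged. Turn it over, which negates displacements, and then slide the black side by +½ to align the attachments. This defines an orientation-preserving diffeomorphism Σ_{G°} → Σ_G. The displacements become +¼ for tails and +¾ for heads. So exactly the head curves are twisted by τ_{C_f}.

The diffeomorphism lifts equivariantly because ∂f is contractible in T. Thus (★) passes from G to G°. This completes the proof of Theorem A. ∎

## 8. Proof of Theorem B

We use the definition of 𝔉uk W in [UY, §4]. The polygon count is that of [FU1]. We must also check exactness, gradings and signs for the actual fibre.

Identify W⁻¹(0) with the interior of Σ_G by ψ. The complement of the curves C_f consists of one polygon for each node and one punctured polygon for each zigzag. Orient each C_f counterclockwise in T.

**Exactness.** The only linear relation among the classes [C_f] ∈ H₁(G) is that their sum is zero. The cycle ΣC_f bounds the difference of the black and white node polygons.

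After an isotopy, these two sets of polygons have equal total area. The periods of the Liouville form on the C_f then sum to zero, so they are the periods of a closed 1-form. Choose this form bounded on the cylindrical ends. The symplectic isotopy with the opposite flux makes all C_f exact simultaneously.

Isotopic exact essential curves are Hamiltonian isotopic. So this configuration computes 𝔉uk W.

**Gradings.** The grading is defined by the quadratic differential (d log x ∧ d log y/dW)². At a puncture belonging to the side [v_i,v_{i+1}], it vanishes to order 2ρ_i−2. By Theorem A(2) and Lemma 3.1, these punctures correspond to the zigzags of type i.

Choose any gradings of the vanishing cycles. Let deg e be the index of the crossing e, viewed as a morphism from C_{e⁻} to C_{e⁺}. In the reverse direction its index is 1 − deg e. The turning number formula, applied to the two kinds of complementary polygon, gives

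Σ_{e∋ν} (1 − deg e) = 2 and Σ_{e∈z} deg e = 2 + (2ρ_i−2) = 2ρ_i.

The function 1 − 2[e∈D] satisfies the same equations, by Lemma 3.1. The difference of the two functions is therefore an integral 1-cocycle on the cell decomposition of T dual to G. It vanishes on the zigzag classes, which span H₁(T;ℚ). So it is a coboundary.

After shifting the gradings, we thus have deg e = 1 − 2[e∈D]. As morphisms from earlier to later objects, edges outside D have degree 1 and edges in D have degree 2.

**Operations.** An immersed polygon cannot cover a region containing a puncture. Every side of a node polygon borders such a region. So the node polygons are the only ones that contribute.

Their sides occur counterclockwise in Σ_G in the order of the arrows. Each therefore gives one operation, with output ±e_ν and inputs the other edges at ν.

**Signs.** All deg e are odd. The orientations induced by the gradings therefore agree with ours, up to reversing all of them.

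By Seidel's rule, as stated in [UY, §4], the sign exponent of a polygon has two parts. The orientation part is (valence − 1) at nodes of one colour and 0 at nodes of the other. The spin part counts branch points on the boundary. There is one branch point on each C_f, and it lies on exactly one node polygon.

If G has k black nodes, it has 2k+d edges. The sum of all exponents is then

(2k + d − k) + d ≡ k (mod 2).

So the product of all signs is (−1)^k, as in 𝒜^→.

Changing the sign of the generator e changes the signs at the two ends of e. Since G is connected, such changes make every white sign + and every black sign −. This identifies 𝔉uk W with 𝒜^→. ∎

## References

- [FHKV] B. Feng, Y.-H. He, K. Kennaway, C. Vafa, *Dimer models from mirror symmetry and quivering amoebae*, Adv. Theor. Math. Phys. 12 (2008).
- [Fo] J. Forsgård, *On dimer models and coamoebas*, Ann. Inst. Henri Poincaré D 6 (2019).
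- [FU1] M. Futaki, K. Ueda, *Exact Lefschetz fibrations associated with dimer models*, arXiv:0912.1656.
- [FU2] M. Futaki, K. Ueda, *Dimer models and homological mirror symmetry for triangles*, arXiv:1004.3620.
- [GK] A. Goncharov, R. Kenyon, *Dimers and cluster integrable systems*, arXiv:1107.5588.
- [GPS] S. Ganatra, J. Pardon, V. Shende, *Microlocal Morse theory of wrapped Fukaya categories*, Ann. of Math. 199 (2024).
- [Gu] D. Gulotta, *Properly ordered dimers, R-charges, and an efficient inverse algorithm*, arXiv:0807.3012.
- [HK] P. Hacking, A. Keating, *Homological mirror symmetry for log Calabi–Yau surfaces*, with an appendix by W. Lutz, arXiv:2005.05010.
- [IU1] A. Ishii, K. Ueda, *A note on consistency conditions on dimer models*, arXiv:1012.5449.
- [IU2] A. Ishii, K. Ueda, *Dimer models and exceptional collections*, arXiv:0911.4529.
- [Ke] G. Kerr, *Weighted blowups and mirror symmetry for toric surfaces*, arXiv:math/0609162.
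- [Ku] T. Kuwagaki, *The nonequivariant coherent-constructible correspondence for toric stacks*, Duke Math. J. 169 (2020).
- [LP] Y. Lekili, A. Polishchuk, *Auslander orders over nodal stacky curves and partially wrapped Fukaya categories*, J. Topol. 11 (2018).
- [Mi] G. Mikhalkin, *Decomposition into pairs-of-pants for complex algebraic hypersurfaces*, Topology 43 (2004).
- [Se1] P. Seidel, *Fukaya categories and Picard–Lefschetz theory*, EMS, 2008.
- [Se2] P. Seidel, *Suspending Lefschetz fibrations, with an application to local mirror symmetry*, arXiv:0907.2063.
- [Si] B. Simeonov, *Homological mirror symmetry for orbifold log Calabi–Yau surfaces*, arXiv:2602.04866.
- [STWZ] V. Shende, D. Treumann, H. Williams, E. Zaslow, *Cluster varieties from Legendrian knots*, Duke Math. J. 168 (2019).
- [UY] K. Ueda, M. Yamazaki, *Homological mirror symmetry for toric orbifolds of toric del Pezzo surfaces*, arXiv:math/0703267.
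- [UY2] K. Ueda, M. Yamazaki, *Dimer models for parallelograms*, arXiv:math/0606548.
- [Vi] O. Viro, *Patchworking real algebraic varieties*, arXiv:math/0611382.
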